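\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ve}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Optimally Sparse Shearlet Approximation of Entropy Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shock fronts of hyperbolic equations were one of the original reasons for constructing compactly supported shearlet frames. The known optimality results, however, concern cartoon-like images, and solutions of nonlinear equations need not belong to that model.

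In this paper we prove optimality for the solutions themselves. We consider planar scalar conservation laws with $\det(f'',f''')\ne0$, such as the two-dimensional Burgers equation, and arbitrary bounded, compactly supported data. We first show that the level sets $\{u>v\}$ of an entropy solution have, on average, almost one derivative in the direction $f''(v)$. We then deduce that a fixed compactly supported shearlet frame approximates every such solution in $L^2$ with $N$-term error $O(N^{-1/3+\eps})$, at almost every time and in the time average. No frame achieves an exponent larger than $1/3$, even if it is designed for the given flux. For compactly supported wavelet bases the sharp exponent is $1/4$.
\end{abstract}

\keywords{Conservation laws, nonlinear approximation, optimal sparsity, regularizing effect, shearlets, shocks, wavelets}
\subjclass{Primary: 42C40, 35L65; Secondary: 41A25, 41A46, 35B65}

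\maketitle

\section{Introduction}

An adaptive scheme for a partial differential equation can only be as efficient as the representation of the solution on which it is based. For elliptic problems, Besov regularity theory explains when wavelets are a good choice. For nonlinear hyperbolic problems in several variables, one expects that a directional system should take their place.

This expectation rests on the cartoon model of functions which are $C^2$ apart from a jump along a $C^2$ curve. Curvelets \cite{CD04} and shearlets \cite{GL07,KL11} approximate such functions at an almost optimal rate. Kittipoom, Kutyniok, and Lim \cite{KKL12} constructed compactly supported shearlet frames with this property, and they named the encoding of shock fronts as one of their two motivating applications. But a conservation law does not keep its solutions inside the cartoon model. There may be infinitely many shocks, of all strengths, and even a single shock curve may be merely Lipschitz. Our goal is to determine how sparse the true solutions are, with no assumption on their structure.

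\subsection{Conservation Laws and Parabolic Scaling}

We study entropy solutions of
\begin{equation}\label{eq:law}
\partial_tu+\dv_xf(u)=0,\qquad t>0,\ x\in\RR^2,
\end{equation}
where the curve of velocities $a=f'$ has nonvanishing curvature. The standard example is the Burgers equation
\begin{equation}\label{eq:burgers}
\partial_tu+\partial_{x_1}(u^2/2)+\partial_{x_2}(u^3/3)=0 .
\end{equation}

Suppose that $u$ stays within $\sigma$ of a value $\ell$. The velocities then fill an arc of length about $\sigma$ and width about $\sigma^2$, pointing in the direction $a'(\ell)$. For \eqref{eq:burgers}, the change of variables which normalizes this situation is a symmetry of the equation, and its spatial part is
\[
\begin{pmatrix}1&0\\2\ell&1\end{pmatrix}\begin{pmatrix}\sigma&0\\0&\sigma^2\end{pmatrix}.
\]
These are the matrices which generate shearlets. The amplitude of a wave determines the scale, and its mean value determines the shear. The difficulty is to show that this picture survives the interaction of shocks.

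\subsection{Previous Work}

In one space dimension and for uniformly convex fluxes, DeVore and Lucier \cite{DL90} proved that nonlinear approximation classes are preserved by the evolution. De Lellis and Golse \cite{DG05}, following a suggestion of Lax, estimated the metric entropy of the solutions with bounded data. In several dimensions, directional systems have been analyzed for \emph{linear} transport equations, using ridgelets \cite{GO16} and shearlet-inspired meshes \cite{DKLSW}. We know of no earlier optimality result for a directional system and the solutions of a nonlinear conservation law.

The available regularity theory for \eqref{eq:law} with bounded data is isotropic. For our fluxes, Lions, Perthame, and Tadmor \cite{LPT94} proved $W^{s,1}$ regularity for $s<1/5$, and Tadmor and Tao \cite{TT07} reached $s<1/4$. Smoothness of order $1/4$ corresponds to the rate $N^{-1/8}$. The range conjectured in \cite{LPT94} is $s<1/2$, which cannot be exceeded \cite{Jun14}. Jabin \cite{Jab09} obtained it under the hypothesis that $\dv_xa(u)$ is a measure. An unconditional proof was announced in arXiv:1810.05861, but later work \cite{GGJJ,CHJ26} still treats the statement as a conjecture, and we do not use it. Even the conjectured smoothness would only give the rate $N^{-1/4}$.

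\subsection{Our Contribution}

Our main result is Theorem \ref{theo:main}. For every flux as above, the shearlet coefficients of every entropy solution with bounded, compactly supported data lie in $\ell^p$ for all $p>6/5$, with a uniform bound after integration in time. Keeping the $N$ largest coefficients therefore gives the error $O(N^{-1/3+\eps})$. This applies to the frames of \cite{KKL12} as they stand, and the frame does not depend on the flux. Theorem \ref{theo:lower} shows that the exponent $1/3$ cannot be improved by any frame, nor by any dictionary with polynomial depth search. It also shows that wavelets cannot exceed $1/4$.

The proof rests on an anisotropic regularity estimate, Theorem \ref{theo:reg}. The range $s<1/2$ for our fluxes is a by-product of it, but the shearlet rate needs the directional information \eqref{eq:A}.

We use several ideas from earlier work. The rescaling and the local $L^\infty$ estimate are taken from Silvestre \cite{Sil19}. Blow-up arguments based on the entropy dissipation go back to De Lellis, Otto, and Westdickenberg \cite{DOW03}. Deriving a $BV$ bound from a symmetry and a contraction is an idea of B\'enilan and Crandall \cite{BC81}, and ordered families of solutions appear in Brenier \cite{Bre09}. The lower bounds follow the hypercube method of Donoho \cite{Don01}.

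\subsection{Outline}

Section \ref{sec:setting} introduces the frames and the solutions, and lists the facts which we quote. The regularity estimate and its consequences for level sets are stated in Section \ref{sec:reg}. Section \ref{sec:sparse} contains the approximation theorem and the matching lower bounds. The longer proofs are collected in Section \ref{sec:proofs}.

\section{Shearlet Frames and Entropy Solutions}\label{sec:setting}

We write $\Delta_hg=g(\cdot+h)-g$. Constants, including those implicit in $\lesssim$ and $\approx$, may depend on the flux, the frame, and the exponents $p,s,\eps$. They never depend on the solution. Any further dependence is indicated.

\subsection{Compactly Supported Shearlet Frames}

Fix $M=\operatorname{diag}(c_1,c_2)$ with $c_1,c_2>0$. For $j\ge0$, $|k|\le\lceil2^{j/2}\rceil$, $m\in\ZZ^2$, and a function $\psi$ on $\RR^2$, put
\[
T_{j,k}=\begin{pmatrix}1&-k\\0&1\end{pmatrix}\begin{pmatrix}2^j&0\\0&2^{j/2}\end{pmatrix},
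\qquad \psi_{j,k,m}=2^{3j/4}\psi(T_{j,k}\cdot-Mm).
\]
The \emph{cone-adapted shearlet system} generated by $\phi,\psi\in L^2(\RR^2)$ consists of the functions $\phi(x-c_1m)$, $\psi_{j,k,m}(x_1,x_2)$, and $\psi_{j,k,m}(x_2,x_1)$. We denote the whole system by $(\psi_\lambda)_\lambda$.

\begin{definition}
The system is an \emph{admissible shearlet frame} if it is a frame for $L^2(\RR^2)$, the generators are compactly supported, and for some $\gamma>2$,
\begin{equation}\label{eq:psi}
|\hat\psi(\xi)|\lesssim\min\{1,|\xi_1|^2\}\min\{1,|\xi_1|^{-\gamma}\}\min\{1,|\xi_2|^{-\gamma}\}.
\end{equation}
\end{definition}

The frames for $L^2(\RR^2)$ constructed in \cite[Sec.~4]{KKL12} are admissible. For $g\in L^2(\RR^2)$, we let $g_N$ be the function synthesized with the canonical dual frame from the $N$ coefficients $\langle g,\psi_\lambda\rangle$ of largest modulus.

\subsection{Entropy Solutions}

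We normalize the range of values to $I=[-1,1]$.

\begin{definition}
A flux $f\in C^3(I;\RR^2)$ is \emph{curved} if $a=f'$ satisfies $\det(a'(v),a''(v))\ne0$ for all $v\in I$.
\end{definition}

A curved flux is fixed from now on. With $z=(t,x)$ and $F(v)=(v,f(v))$, equation \eqref{eq:law} reads $\dv F(u)=0$. For measurable $I$-valued functions $u,w$ on an open subset of $\RR^3$, define the distribution
\[
\kappa(u,w)=-\dv\bigl[\sgn(u-w)(F(u)-F(w))\bigr].
\]
Then $u$ is an \emph{entropy solution} if $\kappa(u,v)\ge0$ for every constant $v\in I$. Taking $v=\pm1$ shows that it is a weak solution. Its \emph{dissipation} is the measure $\mu[u]=\int_I\kappa(u,v)\,dv$. As a distribution, $\kappa(u,w)$ depends continuously on $u,w\in L^1_{loc}$ and on the flux. Below, ``solution'' always means entropy solution.

\begin{definition}
The class $\cS$ consists of the Kruzhkov solutions of \eqref{eq:law} whose initial data are measurable, take values in $I$, and vanish outside $[0,1]^2$.
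\end{definition}

By finite speed of propagation, the functions $u(t)$ with $u\in\cS$ and $t\le1$ are supported in a fixed compact set.

\subsection{Rescaling}

Let $B=(-1,1)^3$ and $d(z)=1-\|z\|_\infty$. For $\ell\in I$ and $0<\sigma\le1$, define the $3\times3$ matrix
\[
L_{\ell,\sigma}=\bigl(F'(\ell)\ \big|\ \sigma F''(\ell)\ \big|\ \tfrac12\sigma^2F'''(\ell)\bigr).
\]
Since $f$ is curved, $|\det L_{\ell,\sigma}|\approx\sigma^3$ and $\|L_{\ell,\sigma}^{-1}\|\lesssim\sigma^{-2}$. By Taylor's formula there is $C_0\ge1$ such that
\begin{gather}
C_0^{-1}\sigma^2B\subset L_{\ell,\sigma}B\subset C_0B,\label{eq:G1}\\
L_{\ell',\sigma'}B\subset C_0L_{\ell,\sigma}B\qquad\text{if }|\ell-\ell'|\le5\sigma,\ \sigma'\le2\sigma.\label{eq:G2}
\end{gather}
For $|\ell|\le1-\sigma$, the rescaled flux
\[
F_{\ell,\sigma}(v)=\sigma^{-1}L_{\ell,\sigma}^{-1}\bigl(F(\ell+\sigma v)-F(\ell)\bigr),\qquad v\in I,
\]
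again has first component $v$ and is curved. As $\sigma\to0$, it converges in $C^3(I)$, uniformly in $\ell$, to the Burgers flux $F_*(v)=(v,v^2/2,v^3/3)$.

Rescaling leaves $F_*$ unchanged. Rescaling by $(\ell,\sigma)$ and then by $(\ell',\theta)$ is the same as rescaling by $(\ell+\sigma\ell',\sigma\theta)$, and the corresponding matrices multiply. Hence
\[
\cF=\{F,F_*\}\cup\{F_{\ell,\sigma}:0<\sigma\le1,\ |\ell|\le1-\sigma\}
\]
is a family of curved fluxes which is compact in $C^3(I)$ and closed under rescaling. We choose $C_0$ uniformly over $\cF$.

The following facts are known.

\begin{proposition}\label{prop:known}
For solutions with fluxes in $\cF$, the following hold.
\begin{itemize}
\item[(i)] If $u,w$ are solutions with the same flux, then $\kappa(u,w)\ge0$.
\item[(ii)] In that case $\max\{u,w\}$ satisfies the entropy inequalities for all convex nondecreasing entropies, and $\min\{u,w\}$ for all convex nonincreasing ones.
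\item[(iii)] Every sequence of solutions on $B$ has a subsequence converging in $L^1(B)$.
\item[(iv)] There is $\gamma_0>0$ such that, for every solution on $\{|z|<2\}$ and every $v\in I$,
\[
\|(u-v)_\pm\|_{L^\infty(|z|<1)}\lesssim\|(u-v)_\pm\|_{L^1(|z|<2)}^{\gamma_0}.
\]
\end{itemize}
\end{proposition}

Part (i) is Kruzhkov's inequality \cite{Kru70}, and (ii) is \cite[Lem.~2.2]{Sil19}. Part (iii) follows from velocity averaging \cite{LPT94}, see \cite[Prop.~5.1]{Sil19}. Part (iv) is \cite[Thm.~6.1]{Sil19}, applied to the truncations. The nondegeneracy condition required in (iii) and (iv) holds uniformly over $\cF$ by \cite[Prop.~2.6]{Sil19}.

By (i), every compactly supported Lipschitz function $\zeta\ge0$ satisfies
\begin{equation}\label{eq:test}
0\le\int\zeta\,d\kappa(u,w)\lesssim\int|\nabla\zeta|\,|u-w|\,dz.
\end{equation}

\section{An Anisotropic Regularity Estimate}\label{sec:reg}

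From now on the amplitudes $\sigma,\sigma',\theta$ belong to $\{1,\frac12,\frac14,\dots\}$.

\subsection{Cells}

We measure regularity by the size of the adapted boxes on which a solution is nearly constant.

\begin{definition}
Let $u$ be a solution on $B$ with flux in $\cF$. A \emph{$(\sigma,\tau)$-cell} of $u$ with center $z$ and level $\ell$, where $|\ell|\le1-\sigma$, is a set
\[
Q=z+\tau L_{\ell,\sigma}B\subset B
\]
on which $|u-\ell|\le\sigma$ almost everywhere. We let $\tau_\sigma(z)=\tau_\sigma[u](z)\in[0,1]$ be the supremum of all $\tau$ for which $z$ is the center of a $(\sigma,\tau)$-cell, with $\sup\emptyset=0$.
\end{definition}

The function $\tau_\sigma$ is lower semicontinuous. For a cell $Q$, the function
\[
u_Q(y)=\sigma^{-1}\bigl(u(z+\tau L_{\ell,\sigma}y)-\ell\bigr),\qquad y\in B,
\]
is a solution on $B$ for the rescaled flux.

Near a strong shock, $\tau_\sigma$ tends to zero, and $\tau_\sigma^{-1}$ need not be integrable. The next theorem says that every smaller power is integrable, with almost no loss as $\sigma\to0$. It is proved in Subsection \ref{subsec:proofreg}.

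\begin{theorem}\label{theo:reg}
Let $\frac12<s<1$ and $\eps>0$. For every solution $u$ on $B$ with flux in $\cF$ and every $\sigma$,
\[
W_\sigma(u):=\int_B\tau_\sigma(z)^{-s}\,dz\lesssim\sigma^{-\eps}.
\]
\end{theorem}

\subsection{Regularity of Level Sets}

Let $\chi_v$ be the indicator function of $\{u>v\}$. We identify $h\in\RR^2$ with $(0,h)\in\RR^3$. By \eqref{eq:G1}, for almost every $z$,
\begin{equation}\label{eq:jump}
|\Delta_hu(z)|>2\sigma\quad\Longrightarrow\quad\tau_\sigma(z)\le C_0|h|\sigma^{-2},
\end{equation}
because otherwise $z$ and $z+h$ lie in a common cell.

\begin{proposition}\label{prop:level}
Let $u\in\cS$ and $\frac12<s<1$. With norms taken over $(0,1)\times\RR^2$, we have for all $r\in\RR$ and $h\in\RR^2$
\begin{gather}
\int_I\|\Delta_{ra'(v)}\chi_v\|_1\,dv\lesssim|r|^s,\label{eq:A}\\
\|\Delta_hu\|_2^2\lesssim|h|^s,\qquad \int_I\|\Delta_h\chi_v\|_1\,dv=\|\Delta_hu\|_1\lesssim|h|^{s/2}.\label{eq:B}
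\end{gather}
\end{proposition}

\begin{proof}
Since $u$ has bounded support for $t\le1$, we may assume $|r|,|h|\le1$. The differences then vanish outside a fixed number of translates of $B$ contained in $(0,2)\times\RR^2$, and we work in one of them. Theorem \ref{theo:reg} with $\eps=(1-s)/2$ gives $|\{\tau_\sigma\le\tau\}|\lesssim\tau^s\sigma^{-\eps}$. By \eqref{eq:jump},
\[
\|\Delta_hu\|_2^2\lesssim\sum_\sigma\sigma^2(|h|\sigma^{-2})^s\sigma^{-\eps}\lesssim|h|^s .
\]
The $L^1$ bound follows from the Cauchy--Schwarz inequality.

For \eqref{eq:A}, consider the pairs $(z,v)$ with $2\sigma<|u(z)-v|\le4\sigma$. Discarding a null set, we may assume that $z$ and $z'=z+rF''(v)$ are Lebesgue points of $u$. Suppose that $\tau_\sigma(z)>C_0|r|/\sigma$. Every cell of amplitude $\sigma$ centered at $z$ has a level with $|\ell-v|\le5\sigma$. Since $\sigma F''(v)$ is a column of $L_{v,\sigma}$, \eqref{eq:G2} shows that one of these cells contains $z'$. Hence $|u(z')-u(z)|\le2\sigma$, and $\chi_v(z')=\chi_v(z)$. The left side of \eqref{eq:A} is therefore bounded by a multiple of
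\[
\sum_\sigma\sigma\,\bigl|\{\tau_\sigma\le C_0|r|/\sigma\}\bigr|\lesssim|r|^s\sum_\sigma\sigma^{1-s-\eps}\lesssim|r|^s.\qedhere
\]
\end{proof}

Since $\|\Delta_hu(t)\|_{L^1(\RR^2)}$ is nonincreasing in $t$, \eqref{eq:B} implies that $u(t)\in W^{s,1}(\RR^2)$ for all $s<1/2$ and $t>0$. Estimate \eqref{eq:A} gives twice this smoothness in a direction which turns with the level.

\section{Optimally Sparse Approximation}\label{sec:sparse}

\subsection{Shearlet Coefficients at a Fixed Scale}

Fix an admissible shearlet frame. By \eqref{eq:psi}, $\psi$ is of class $C^1$ and has two vanishing moments on each horizontal line. Thus $\psi=\partial_1\varphi$, where $\varphi\in C^1_c(\RR^2)$ has integral zero on each horizontal line. Moreover, $\varphi$ satisfies \eqref{eq:psi} with $|\xi_1|^2$ replaced by $|\xi_1|$. Let $e_1=(1,0)$.

\begin{lemma}\label{lem:l2}
For $g\in L^2(\RR^2)$ and $j\ge0$,
\[
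\sum_{k,m}|\langle g,\psi_{j,k,m}\rangle|^2\lesssim\|\Delta_{2^{-j}e_1}g\|_2^2+\int_0^1\|\Delta_{r2^{-j}e_1}g\|_2^2\,dr .
\]
\end{lemma}

\begin{proof}
The periodization of $|\hat\varphi|$ over $M^{-1}\ZZ^2$ is bounded. Hence, by Parseval's identity and the Cauchy--Schwarz inequality,
\[
\sum_{k,m}|\langle g,\varphi_{j,k,m}\rangle|^2\lesssim\|g\|_2^2\,\sup_\xi\sum_{k\in\ZZ}|\hat\varphi(\xi_1,\xi_2+k\xi_1)|\lesssim\|g\|_2^2 .
\]
Here the last sum is at most a multiple of $\min\{1,|\xi_1|\}(1+|\xi_1|^{-1})$. The same bound holds for $\psi$. Put $\bar g=\int_0^1g(\cdot+r2^{-j}e_1)\,dr$. Since $\psi_{j,k,m}=2^{-j}\partial_1\varphi_{j,k,m}$, we have
\[
\langle g,\psi_{j,k,m}\rangle=\langle g-\bar g,\psi_{j,k,m}\rangle-\langle\Delta_{2^{-j}e_1}g,\varphi_{j,k,m}\rangle,
\]
and the claim follows.
\end{proof}

The next estimate converts smoothness in one direction into decay in the shear parameter. For $e\in\RR^2$, let
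\[
[g]_{e,s}=\int_\RR\|\Delta_{re}g\|_{L^1(\RR^2)}\,|r|^{-1-s}\,dr .
\]

\begin{lemma}\label{lem:l1}
For $g\in L^\infty(\RR^2)$, $v\in I$, $0<s<1$, and $j\ge0$,
\[
\sum_{k,m}|\langle g,\psi_{j,k,m}\rangle|\lesssim2^{j(5/4-s)}\bigl([g]_{a'(v),s}+[g]_{e_1,s/2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be supported in $\{|y|\le R\}$. Consider a function $\vartheta$ supported in this disc, with $|\vartheta|\lesssim1$, whose integral vanishes on every line parallel to a vector $\omega$ with $|\omega|\ge1$. Write such a line as $y_0+\RR\omega$ with $y_0\perp\omega$. In $\langle G,\vartheta\rangle$ we may subtract from $G$, on this line, its mean over $y_0+[-R,R]\omega$. This gives
\[
|\langle G,\vartheta\rangle|\lesssim\int_{|y|\le R}\int_{|r|\le2R}|\Delta_{r\omega}G(y)|\,dr\,dy .
\]
We apply this to the translates of $G=g\circ T_{j,k}^{-1}$ and sum over $m$. If $T_{j,k}^{-1}\omega=\delta e$ with $\delta\in\RR$, then for every $s'\in(0,1)$,
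\begin{equation}\label{eq:line}
\sum_m|\langle g,\vartheta_{j,k,m}\rangle|\lesssim2^{3j/4}\int_{|r|\le2R}\|\Delta_{r\delta e}g\|_1\,dr\lesssim2^{3j/4}|\delta|^{s'}[g]_{e,s'} .
\end{equation}

Write $a'(v)=(b_1,b_2)$ and $n_k=2^{j/2}b_1-kb_2$, so that $T_{j,k}a'(v)=2^{j/2}(n_k,b_2)$. If $|n_k|\ge1$, put $\omega=(1,b_2/n_k)$ and decompose
\[
\psi=\omega\cdot\nabla\varphi-\frac{b_2}{n_k}\,\partial_2\varphi .
\]
The first term has integral zero on lines parallel to $\omega$, and $T_{j,k}^{-1}\omega=2^{-j/2}n_k^{-1}a'(v)$. The second has integral zero on horizontal lines, and $T_{j,k}^{-1}e_1=2^{-j}e_1$. Using \eqref{eq:line} with $s'=s$ and $s'=s/2$, respectively, we obtain
\[
\sum_m|\langle g,\psi_{j,k,m}\rangle|\lesssim2^{j(3/4-s/2)}(1+|n_k|)^{-s}\bigl([g]_{a'(v),s}+[g]_{e_1,s/2}\bigr).
\]
If $|n_k|<1$, the same bound follows from \eqref{eq:line} with $\vartheta=\psi$ and $\omega=e_1$.

It remains to sum over $|k|\le\lceil2^{j/2}\rceil$. Recall that $|a'(v)|\approx1$. If $|b_2|\le|b_1|/4$, then $|n_k|\gtrsim2^{j/2}$ for all these $k$. Otherwise the $n_k$ form an arithmetic progression with step $|b_2|\gtrsim1$. In both cases $\sum_k(1+|n_k|)^{-s}\lesssim2^{j(1-s)/2}$.
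\end{proof}

\subsection{Sparse Approximation of Entropy Solutions}

We can now prove the main result. It also covers nonlinear functions of the solution, such as the fluxes and entropies which a numerical scheme has to evaluate.

\begin{theorem}\label{theo:main}
Let $f$ be a curved flux and $(\psi_\lambda)_\lambda$ an admissible shearlet frame.
\begin{itemize}
\item[(i)] For $\frac65<p<2$ and every Lipschitz function $\Phi:I\to\RR$ with $\Phi(0)=0$,
\[
\sup_{u\in\cS}\int_0^1\sum_\lambda|\langle\Phi(u(t)),\psi_\lambda\rangle|^p\,dt<\infty .
\]
\item[(ii)] For every $\eps>0$ there is a constant $C$ with the following property. For each $u\in\cS$ there is a function $K\ge0$ with $\int_0^1K(t)\,dt\le C$ such that
\[
\|u(t)-u(t)_N\|_2\le K(t)\,N^{-1/3+\eps}\qquad\text{for all }N\ge1,\ 0<t<1 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
The translates of $\phi$ contribute a bounded number of bounded coefficients. The two cones are interchanged by swapping the coordinates, so it suffices to consider $c_{j,k,m}(t)=\langle\Phi(u(t)),\psi_{j,k,m}\rangle$. Let $\frac12<s<1$. Lemma \ref{lem:l2} and \eqref{eq:B} give
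\[
\int_0^1\sum_{k,m}|c_{j,k,m}(t)|^2\,dt\lesssim2^{-js}.
\]
Proposition \ref{prop:level}, used with an exponent between $s$ and $1$, gives
\[
\int_0^1\!\!\int_I\bigl([\chi_v(t)]_{a'(v),s}+[\chi_v(t)]_{e_1,s/2}\bigr)\,dv\,dt\lesssim1 .
\]
Now $\Phi(u)=\Phi(-1)+\int_I\Phi'(v)\chi_v\,dv$, and $\psi$ has mean zero. Applying Lemma \ref{lem:l1} to each $\chi_v(t)$, with its own direction $a'(v)$, yields
\[
\int_0^1\sum_{k,m}|c_{j,k,m}(t)|\,dt\lesssim2^{j(5/4-s)}.
\]
By H\"older's inequality,
\[
\int_0^1\sum_{k,m}|c_{j,k,m}(t)|^p\,dt\lesssim2^{j(5/4-s)(2-p)}\,2^{-js(p-1)}=2^{j(\frac54(2-p)-s)} .
\]
For $p>6/5$ we have $\frac54(2-p)<1$, so this is summable in $j$ when $s$ is close to $1$. This proves (i).

The synthesis operator of the dual frame is bounded on $\ell^2$. Hence
\[
\|u(t)-u(t)_N\|_2\lesssim N^{1/2-1/p}\,\|(\langle u(t),\psi_\lambda\rangle)_\lambda\|_{\ell^p}.
\]
Since $\frac56-\frac12=\frac13$, (ii) follows from (i).
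\end{proof}

\subsection{Optimality}

We call a frame $(\phi_\lambda)_\lambda$ \emph{isotropic} if each $\phi_\lambda$ is supported in a disc of some radius $r_\lambda$ and $\|\Delta_h\phi_\lambda\|_2^2\lesssim|h|/r_\lambda$ for all $h$. Examples are the usual bivariate Haar and Daubechies bases, and all dyadic wavelet frames with finitely many compactly supported Lipschitz generators. The following theorem is proved in Subsection \ref{subsec:prooflower}.

\begin{theorem}\label{theo:lower}
Let $f$ be a curved flux.
\begin{itemize}
\item[(i)] For every frame $(\phi_\lambda)_\lambda$ of $L^2(\RR^2)$ and $1\le p<\frac65$,
\[
\sup_{u\in\cS}\int_0^1\|(\langle u(t),\phi_\lambda\rangle)_\lambda\|_{\ell^p}\,dt=\infty .
\]
\item[(ii)] For an isotropic frame, the same holds for $1\le p<\frac43$.
\item[(iii)] Let $(\phi_i)_{i\ge1}$ be any sequence in $L^2(\RR^2)$, and let $\alpha\ge1$. Let $\operatorname{err}_N(g)$ be the least $L^2$ error in approximating $g$ by a linear combination of $N$ of the $\phi_i$ with $i\le N^\alpha$. Then there is $c>0$ such that, for all $N\ge2$,
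\[
\sup_{u\in\cS}\int_0^1\operatorname{err}_N(u(t))\,dt\ge c\,(N\log N)^{-1/3}.
\]
\end{itemize}
\end{theorem}

Some comments on the two theorems are in order.
\begin{itemize}
\item[(a)] In an orthonormal basis, the $\ell^p$ norm of the coefficients of $g$ is at most a multiple of $\|g\|_2+\sum_n2^{n(1/p-1/2)}\|g-g_{2^n}\|_2$. By (ii), an isotropic basis therefore cannot have a time-averaged error $O(N^{-r})$ on $\cS$ with $r>1/4$. By \eqref{eq:B}, piecewise constants on uniform grids already attain every $r<1/4$. So on $\cS$, adaptivity does not improve the exponent of wavelets.
\item[(b)] The exponent $1/3$ needs the curvature. If $f\in C^4$ and $\det(a'(0),a''(0))=0$, then $a([0,\delta])$ lies in a rectangle with sides $O(\delta)$ and $O(\delta^3)$. The proof of (i), with this rectangle, then excludes $p<4/3$ for every frame.
\item[(c)] We lose a factor $N^\eps$ rather than a logarithm, and $K(t)$ is only shown to be finite for almost every $t$. We do not know whether these restrictions can be removed. Optimality refers to the worst case over bounded data, and the results concern the representation of solutions, not their computation.
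\end{itemize}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{theo:reg}}\label{subsec:proofreg}

Fix $s\in(\frac12,1)$, and put
\[
\beta=\tfrac12(1+s),\qquad W^*_\sigma(u)=\max_{\sigma'\ge\sigma}W_{\sigma'}(u)\ge1,\qquad \ve=(0,0,1).
\]
A class of solutions on $B$ is called \emph{regular} if, for every $\eps>0$, the bound $W_\sigma(u)\lesssim\sigma^{-\eps}$ holds uniformly on the class. We prove in turn that the following three classes are regular:
\begin{itemize}
\item $\cU_0$, the solutions with flux $F_*$ and $\mu[u]=0$;
\item $\cU_1$, the solutions with flux $F_*$ such that $\kappa(u,u(\cdot+r\ve))=0$ on $B\cap(B-r\ve)$ for every $r\in\RR$;
\item $\cU_2$, all solutions with flux in $\cF$.
\end{itemize}
The reason is that on most cells of small amplitude, a member of one class is close, after rescaling, to a member of the preceding class.

\subsubsection{Solutions without Dissipation}

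We begin with an observation. Let $\sigma\le\frac12$, and suppose that $|u-\ell|\le2\sigma$ on $z+\tau L_{\ell,\sigma}B\subset B$. Replacing $\ell$ by the nearest point of $[-1+2\sigma,1-2\sigma]$ preserves this inequality. By \eqref{eq:G2}, it follows that
\begin{equation}\label{eq:double}
\tau_{2\sigma}(z)\ge\tau/C_0 .
\end{equation}

\begin{lemma}\label{lem:free}
If $u\in\cU_2$ and $\mu[u]=0$, then $\tau_\sigma(z)\gtrsim d(z)$ for all $z\in B$ and all $\sigma$. In particular, $\cU_0$ is regular.
\end{lemma}

\begin{proof}
Denote the flux of $u$ by $F$. By continuity, $\kappa(u,v)=0$ for every $v$. Together with $\dv F(u)=0$, this gives $\dv\int_v^1F'(v')\chi_{v'}\,dv'=0$. Differentiating from the right yields $F'(v)\cdot\nabla\chi_v=0$. So the set $\{u>v\}$ is invariant in the direction $F'(v)$, within $B$ and up to null sets.

By \eqref{eq:double} we may assume that $\sigma$ is small. Fix $z_0\in B$, and let $\tau=c\,d(z_0)$ with a small constant $c$. For $|\ell|\le1-\sigma$, put $Q=z_0+\tau L_{\ell,\sigma}B$ and $v_i=\ell+i\sigma/4$ for $i=1,2,3$. The vectors $L_{\ell,\sigma}^{-1}F'(v_i)$ are close to the basis $(1,i/4,i^2/16)$. Thus each $h\in2\tau L_{\ell,\sigma}B$ equals $\sum_it_iF'(v_i)$ with $|t_i|\lesssim\tau$. For $z\in Q$, we travel from $z+h$ to $z$ along $F'(v_3)$, $F'(v_2)$, $F'(v_1)$, in this order. The path stays in $B$ if $c$ is small. By the invariance and Fubini's theorem, for almost all pairs $z,z'\in Q$,
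\begin{equation}\label{eq:chain}
u(z')>\ell+\tfrac34\sigma\quad\Longrightarrow\quad u(z)>\ell+\tfrac14\sigma .
\end{equation}

Choose $\ell_0\in I$ such that $|u-\ell_0|<\sigma/4$ on a subset of $z_0+\tau C_0^{-1}\sigma^2B$ of positive measure. By \eqref{eq:G1}, this subset lies in $Q$. Let $\ell$ be the point of $[-1+\sigma,1-\sigma]$ nearest to $\ell_0$. If $u>\ell+\sigma$ on a subset of $Q$ of positive measure, then $\ell<1-\sigma$ and hence $\ell_0\le\ell$. This contradicts \eqref{eq:chain}. Symmetrically, $u\ge\ell-\sigma$ on $Q$. So $Q$ is a cell.

The last assertion holds because $d^{-s}$ is integrable on $B$.
\end{proof}

\subsubsection{Estimates at a Fixed Amplitude}

\begin{lemma}\label{lem:fixed}
\begin{itemize}
\item[(i)] For each $\sigma$ there is $C_\sigma$ such that all $u\in\cU_2$ and $\tau>0$ satisfy $|\{\tau_\sigma<\tau\}|\le C_\sigma\tau$ and $W_\sigma(u)\le C_\sigma$.
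\item[(ii)] Let $u_n\in\cU_2$ converge to $u$ in $L^1(B)$, with fluxes converging in $\cF$. Then $\limsup_nW_\sigma(u_n)\le C_1W_{\sigma/2}(u)$, where $C_1$ is independent of $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
In the situation of (ii), let $Q$ be a $(\sigma/2,\tau)$-cell of $u$ with center $z$ and level $\ell$. Then $(|u_n-\ell|-\sigma/2)_+\to0$ in $L^1(Q)$. By Proposition \ref{prop:known}(iv), this convergence is uniform on compact subsets of $Q$. For large $n$ we may thus apply \eqref{eq:double} to $u_n$, with $\sigma/2$ and $\tau/2$. We obtain
\begin{equation}\label{eq:lsc}
\liminf_n\tau_\sigma[u_n](z)\ge(2C_0)^{-1}\tau_{\sigma/2}[u](z).
\end{equation}

Next, there is $\eta=\eta(\sigma)>0$ such that $\mu[u](B)\le\eta$ implies $\tau_\sigma(0)\ge\eta$. Otherwise a sequence of counterexamples with $\eta\to0$ would have a subsequence converging to a solution without dissipation, contrary to \eqref{eq:lsc} and Lemma \ref{lem:free}. Applying this to $u(z+r\,\cdot)$ shows that
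\[
d(z)>2r,\quad\tau_\sigma(z)<\eta r\qquad\Longrightarrow\qquad\mu[u](z+rB)>\eta r^2 .
\]
By \eqref{eq:test} with $\zeta=\min\{1,(2d/r-1)_+\}$, we have $\mu[u](\{d>r\})\lesssim1$. Fubini's theorem now gives $|\{\tau_\sigma<\eta r\}|\lesssim r+r/\eta$. Since $s<1$, this proves (i).

It also shows that the functions $\tau_\sigma[u_n]^{-s}$ are uniformly integrable. Hence \eqref{eq:lsc} implies (ii).
\end{proof}

\subsubsection{Iteration over the Amplitude}

We first cover $B$ by cells. Fix $u\in\cU_2$ and $\sigma$. For dyadic $\tau<1$, choose at each point of $Z_\tau=\{\tau<\tau_\sigma\le2\tau\}$ a $(\sigma,\tau)$-cell centered there. Let $\cQ_\tau$ be a maximal subfamily whose concentric dilates by the factor $(1+C_0)^{-1}$ are disjoint.

Two intersecting cells of amplitude $\sigma$ have levels at distance at most $2\sigma$, so \eqref{eq:G2} applies to them. By maximality, $\cQ_\tau$ therefore covers $Z_\tau$. A comparison of volumes shows that its overlap is bounded by a constant. Moreover, $\tau_\sigma\le(C_0+2)\tau$ on each $Q\in\cQ_\tau$. Indeed, a $(\sigma,\tau')$-cell centered in $Q$ with $\tau'>C_0\tau$ contains a $(\sigma,\tau'-C_0\tau)$-cell concentric with $Q$. Consequently
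\begin{equation}\label{eq:cover}
\sum_\tau\sum_{Q\in\cQ_\tau}|Q|\tau^{-s}\le C_2W_\sigma(u).
\end{equation}
By Lemma \ref{lem:fixed}(i), the sets $Z_\tau$ cover almost all of $B$. A $(\theta,\tau')$-cell of $u_Q$ corresponds to a $(\theta\sigma,\tau\tau')$-cell of $u$. Hence
\begin{equation}\label{eq:submult}
W_{\theta\sigma}(u)\le\sum_\tau\sum_{Q\in\cQ_\tau}|Q|\tau^{-s}W_\theta(u_Q).
\end{equation}

\begin{lemma}\label{lem:iter}
Let $\cU',\cU\subset\cU_2$, where $\cU'$ is regular. Suppose that a number $E(Q)\ge0$ is attached to each cell of each $u\in\cU$, with the following properties.
\begin{itemize}
\item[(a)] If $Q_n$ is a $(\sigma_n,\tau_n)$-cell of $u_n\in\cU$, with $\sigma_n\to0$ and $E(Q_n)\to0$, then every $L^1(B)$ limit point of $(u_n)_{Q_n}$ lies in $\cU'$.
\item[(b)] For all $u\in\cU$, $\sigma$, and $\tau$,
\[
\sum_{Q\in\cQ_\tau}|Q|\min\{1,E(Q)\}\lesssim\tau^\beta W^*_\sigma(u).
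\]
\end{itemize}
Then $\cU$ is regular.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Since $\cU'$ is regular, there is $\theta<1$ with
\[
C_1\sup_{w\in\cU'}W_{\theta/2}(w)<\theta^{-\eps}/(2C_2).
\]
By (a), compactness, and Lemma \ref{lem:fixed}(ii), there is $\eta\in(0,1)$ such that
\[
\sigma\le\eta,\quad E(Q)\le\eta\qquad\Longrightarrow\qquad W_\theta(u_Q)\le\theta^{-\eps}/(2C_2).
\]
In the rest of this proof, constants may depend on $\theta$ and $\eta$.

Let $\sigma\le\eta$. By \eqref{eq:cover}, the cells with $E(Q)\le\eta$ contribute at most $\frac12\theta^{-\eps}W_\sigma(u)$ to \eqref{eq:submult}. For the other cells we use Lemma \ref{lem:fixed}(i), the bounded overlap, and (b). Since $s<\beta$, they contribute at most
\[
C\sum_\tau\tau^{-s}\min\{1,\tau^\beta W_\sigma^*(u)\}\le C'W^*_\sigma(u)^{s/\beta}\le\tfrac12W^*_\sigma(u)+C''.
\]
Amplitudes larger than $\theta\eta$ are covered by Lemma \ref{lem:fixed}(i). Altogether,
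\[
W^*_{\theta\sigma}(u)\le\theta^{-\eps}W_\sigma^*(u)+C\qquad\text{for all }\sigma .
\]
Induction gives $W^*_{\theta^n}(u)\lesssim\theta^{-n\eps}$, which proves the lemma.
\end{proof}

\subsubsection{Dissipation in the Class $\cU_1$}

The following lemma is the main step. Let $G_\sigma$ be the open set of points which have a neighborhood on which the essential oscillation of $u$ is at most $2\sigma$. Put $\rho=1/200$.

\begin{lemma}\label{lem:rigid}
Every $u\in\cU_1$ satisfies $\mu[u](G_\sigma\cap\rho B)\lesssim\sigma^2$.
\end{lemma}

\begin{proof}
We work on $\frac12B$ with the translates $u^r=u(\cdot+r\ve)$, $|r|<\frac12$. Call two solutions $w,w'$ \emph{compatible} if $\kappa(w,w')=0$. By hypothesis, the $u^r$ are pairwise compatible. We will rearrange them into solutions of bounded variation.

\medskip
\emph{Step 1: Sorting.} Let $w,w'$ be compatible, and put $w^\vee=\max\{w,w'\}$ and $w^\wedge=\min\{w,w'\}$. The fields $F_*(w^\vee)$ and $F_*(w^\wedge)$ equal
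\[
\tfrac12\bigl[F_*(w)+F_*(w')\pm\sgn(w-w')(F_*(w)-F_*(w'))\bigr],
\]
so $w^\vee$ and $w^\wedge$ are weak solutions. By Proposition \ref{prop:known}(ii), they are then entropy solutions. For every solution $w''$,
\[
\kappa(w^\vee,w'')+\kappa(w^\wedge,w'')=\kappa(w,w'')+\kappa(w',w''),
\]
and all four terms are nonnegative. So $w^\vee$ and $w^\wedge$ are compatible with every solution which is compatible with both $w$ and $w'$. Being ordered, they are also compatible with each other.

A finite list can be sorted by a fixed sequence of such exchanges. Therefore the pointwise order statistics of any $u^{r_1},\dots,u^{r_n}$ are solutions, and they are compatible with every $u^r$.

Now define the distribution function and the decreasing rearrangement
\[
\Theta(z,v)=|\{r:u^r(z)>v\}|,\qquad w_q(z)=-1+|\{v\in I:\Theta(z,v)>q\}|,\quad0<q<1 .
\]
Any two distribution functions and their rearrangements satisfy
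\begin{equation}\label{eq:quantile}
\int_0^1|w_q-\tilde w_q|\,dq=\int_I|\Theta-\tilde\Theta|\,dv .
\end{equation}
For equispaced $r_i$, the functions $\frac1n\#\{i:u^{r_i}(z)>v\}$ converge to $\Theta$ in $L^1(\frac12B\times I)$. By \eqref{eq:quantile}, for almost every $q$ the function $w_q$ is an $L^1$ limit of order statistics. It is thus a solution compatible with every $u^r$.

Since $|\Theta(z+h\ve,v)-\Theta(z,v)|\le|h|$, \eqref{eq:quantile} and Fatou's lemma give
\begin{equation}\label{eq:TV}
\int_0^1|\partial_{x_2}w_q|(\tfrac12B)\,dq\le2 .
\end{equation}
Let $m[w]$ denote the measure $\kappa(w,v)(dz)\,dv$ in the variables $(z,v)$. For almost every $z$, the functions $q\mapsto w_q(z)$ and $r\mapsto u^r(z)$ have the same distribution. Hence
\begin{equation}\label{eq:equi}
\int_0^1m[w_q]\,dq=\int_{-1/2}^{1/2}m[u^r]\,dr .
\end{equation}

\medskip
\emph{Step 2: Bounded variation.} Let $w=w_q$ be one of these solutions, with $V=|\partial_{x_2}w|(\frac12B)<\infty$. We claim that
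\begin{equation}\label{eq:BV}
|Dw|(2\rho B)\lesssim1+V .
\end{equation}
Choose a Lebesgue point $t_0\in(-4\rho,-3\rho)$ of $t\mapsto w(t)\in L^1$ at which $\partial_{x_2}w(t_0)$ has total variation at most $2V/\rho$. The shear symmetry of \eqref{eq:burgers} shows that, for small $\eta$,
\[
w^{(\eta)}(t,x)=w\bigl(t,\ x_1-\eta(t-t_0),\ x_2-2\eta x_1+\eta^2(t-t_0)\bigr)+\eta
\]
is an entropy solution of \eqref{eq:burgers} on $\frac14B$, with values in $[-2,2]$. At time $t_0$, its argument is displaced only in the direction $x_2$, so its $L^1$ distance from $w(t_0)$ is $O(|\eta|(1+V))$.

Both components of the velocity are at most $4$ in modulus, and $26\rho<\frac14$. Kruzhkov's local $L^1$ contraction therefore gives
\[
\|w^{(\eta)}-w\|_{L^1(2\rho B)}\lesssim|\eta|(1+V).
\]
We divide by $\eta$ and let $\eta\to0$. It follows that $1-(t-t_0)\partial_{x_1}w-2x_1\partial_{x_2}w$ is a measure of mass $O(1+V)$ on $2\rho B$. There $t-t_0\ge\rho$, so the same holds for $\partial_{x_1}w$. The equation then gives the bound for $\partial_tw$, and \eqref{eq:BV} follows.

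\medskip
\emph{Step 3: The shocks of $w$.} Let $J$ be the approximate jump set of $w$ in $2\rho B$. Denote the traces by $w^-<w^+$, and let the unit normal $\nu$ point to the side of $w^+$. By the chain rule in $BV$ \cite[Thm.~3.96]{AFP}, a weak solution produces no entropy off $J$, and
\[
m[w]=2P_z(v)\,\mathbf 1_{\{w^-<v<w^+\}}\,dv\,d\mathcal H^2|_J(z),\qquad P_z(v)=\nu\cdot\bigl(F_*(v)-F_*(w^+)\bigr).
\]
For $\mathcal H^2$-almost every $z\in J$, the polynomial $P_z$ vanishes at $w^\pm$ and is nonnegative in between. It is nonzero and has degree at most three. An interior zero would be double, so there is none. Thus
\begin{equation}\label{eq:P}
0<P_z(v)\lesssim(w^+-v)(v-w^-)\qquad\text{for }w^-<v<w^+ .
\end{equation}

Fix such a point $z$. We claim that there is no neighborhood of $z$ on which some $u^r$ takes its values in a compact subinterval of $(w^-,w^+)$. Suppose there is one. By compatibility, the field
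\[
H=\mathbf 1_{\{w>u^r\}}\bigl(F_*(w)-F_*(u^r)\bigr)
\]
is divergence free. Let $H_0$ be a weak-$*$ limit point of $H(z+\eta\,\cdot)$ as $\eta\downarrow0$. It is bounded and divergence free on $\RR^3$. Since $w(z+\eta\,\cdot)\to w^\pm$ in $L^1_{loc}$ on the two half-spaces, $H_0$ vanishes on $\{\nu\cdot y<0\}$. By \eqref{eq:P}, $\nu\cdot H_0\le-c<0$ on $\{\nu\cdot y>0\}$.

Test $H_0$ against the gradient of $(1-|\nu\cdot y|)_+(1-|y'|/R)_+$, where $y'$ is the component of $y$ orthogonal to $\nu$. The normal derivative contributes at least a positive multiple of $R^2$, and the tangential derivatives contribute $O(R)$. For large $R$ this is a contradiction, which proves the claim.

\medskip
\emph{Step 4: Conclusion.} Let $\mathcal O$ be the set of $(z,v)\in2\rho B\times I$ such that, for some $r$, the essential supremum of $|u^r-v|$ on a neighborhood of $z$ is less than $3\sigma$. This set is relatively open and does not depend on $q$.

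Let $z$ be as in Step 3, with $(z,v)\in\mathcal O$ and $w^-<v<w^+$. By the claim, $v$ lies within $3\sigma$ of $w^-$ or of $w^+$. Hence \eqref{eq:P} and \eqref{eq:BV} give
\[
m[w](\mathcal O)\lesssim\sigma^2\int_J(w^+-w^-)\,d\mathcal H^2\lesssim\sigma^2(1+V).
\]
By \eqref{eq:TV} and \eqref{eq:equi}, we obtain $\int m[u^r](\mathcal O)\,dr\lesssim\sigma^2$.

On the other hand, near a point of $G_\sigma$ the values of $u$ lie in an interval of length $2\sigma$, and $\kappa(u,v)$ vanishes there for $v$ outside this interval. It follows that $m[u^r](\mathcal O)\ge\mu[u](G_\sigma\cap\rho B)$ whenever $|r|<\rho$. Integrating over these $r$ proves the lemma.
\end{proof}

\subsubsection{Regularity of $\cU_1$}

We apply Lemma \ref{lem:iter} with $\cU'=\cU_0$, $\cU=\cU_1$, and
\[
E(Q)=\mu[u_Q](B)=\frac{8\tau}{\sigma^2|Q|}\,\mu[u](Q).
\]
Condition (a) follows from the continuity of $\kappa$.

To check (b), note that $u(z+d(z)\,\cdot)\in\cU_1$ for each $z\in B$. Lemma \ref{lem:rigid} thus gives
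\[
\mu[u]\bigl(G_\sigma\cap(z+\rho\,d(z)B)\bigr)\lesssim\sigma^2d(z)^2 .
\]
Each shell $\{D\le d<2D\}$ is covered by $O(D^{-2})$ of these cubes. Therefore
\[
\mu[u](G_\sigma\cap\{d\ge\tau\})\lesssim\sigma^2\log(2/\tau).
\]
The cells of $\cQ_\tau$ which meet $\{d<\tau\}$ have total volume $O(\tau)$, by \eqref{eq:G1} and the bounded overlap. The others lie in $G_\sigma\cap\{d\ge\tau\}$. So the sum in (b) is at most a multiple of $\tau\log(2/\tau)\lesssim\tau^\beta$. Hence $\cU_1$ is regular.

\subsubsection{Regularity of $\cU_2$}

We apply Lemma \ref{lem:iter} again, with $\cU'=\cU_1$ and $\cU=\cU_2$. For a $(\sigma,\tau)$-cell $Q$, let $X=\{h\in\RR^2:\|h\|_\infty\le2C_0\tau\sigma^2\}$ and
\[
E(Q)=\frac{\tau}{\sigma|Q|}\cdot\frac1{|X|}\int_X\kappa\bigl(u,u(\cdot+h)\bigr)\bigl(Q\cap(Q-h)\bigr)\,dh .
\]

To check (a), let $y\in(-2,2)^2$ and $y^\sigma=(0,\sigma y_1,y_2)$. The shift $y^\sigma$ of $u_Q$ corresponds to the shift
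\[
h=\tau L_{\ell,\sigma}\,y^\sigma=\tau\sigma^2L_{\ell,1}(0,y_1,y_2)\in X
\]
of $u$. The map $y\mapsto h$ has Jacobian comparable to $|X|$. A change of variables gives
\[
\int_{(-2,2)^2}\kappa\bigl(u_Q,u_Q(\cdot+y^\sigma)\bigr)\bigl(B\cap(B-y^\sigma)\bigr)\,dy\lesssim E(Q).
\]
Let $w$ be a limit point as in (a). It is a solution with flux $F_*$. Along a subsequence, the integrand tends to zero for almost every $y$, while $y^{\sigma_n}\to y_2\ve$. Thus $\kappa(w,w(\cdot+r\ve))=0$ for almost every $r\in(-2,2)$, and by continuity for every $r$. So $w\in\cU_1$.

To check (b), put $D=\tau^\beta$. We may assume that $2C_0\tau<D$, since otherwise $\tau\gtrsim1$ and (b) follows from the bounded overlap. The cells of $\cQ_\tau$ which meet $\{d<2D\}$ have total volume $O(D)$.

Let $h\in X$. By \eqref{eq:jump} and Chebyshev's inequality, for every $\sigma'\ge\sigma$,
\[
\bigl|\{d>D,\ |\Delta_hu|>2\sigma'\}\bigr|\lesssim\tau^s(\sigma/\sigma')^{2s}\,W^*_\sigma(u).
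\]
We multiply by $\sigma'$ and sum over $\sigma'\ge\sigma$. Because $2s>1$, this yields
\[
\int_{\{D<d<2D\}}|\Delta_hu|\,dz\lesssim\sigma\bigl(D+\tau^sW^*_\sigma(u)\bigr).
\]
Now \eqref{eq:test} with $\zeta=\min\{1,(d/D-1)_+\}$ gives
\[
\kappa\bigl(u,u(\cdot+h)\bigr)(\{d\ge2D\})\lesssim\sigma\bigl(1+\tau^{s-\beta}W_\sigma^*(u)\bigr).
\]
By the bounded overlap, the cells contained in $\{d\ge2D\}$ therefore satisfy
\[
\sum_Q|Q|E(Q)\lesssim\tau+\tau^{1+s-\beta}W^*_\sigma(u)\lesssim\tau^\beta W^*_\sigma(u),
\]
since $1+s-\beta=\beta$. This is (b). Hence $\cU_2$ is regular, and Theorem \ref{theo:reg} is proved. \qed

\subsection{Proof of Theorem \ref{theo:lower}}\label{subsec:prooflower}

\subsubsection{A Hypercube of Solutions}

For small $\delta>0$, let
\[
\Pi=\{\delta y_1a'(0)+\tfrac12\delta^2y_2a''(0):\|y\|_\infty\le1\},
\]
and let $U$ be the solution with initial datum $\delta\mathbf 1_\Pi$. The rescaled fluxes $F_{0,\delta}$ have uniformly bounded velocities. So for $t\le1$ the function $U(t)$ is supported in $ta(0)+C_3\Pi$, with $C_3$ independent of $\delta$. Also $0\le U\le\delta$ and $\int U(t)=\delta|\Pi|\approx\delta^4$. Hence $\|U(t)\|_2^2\approx\delta^5$.

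Put $h=2C_3\delta^2a''(0)$. Choose $n\approx\delta^{-3}$ points $x^i$ such that the $2n$ sets $x^i+C_3\Pi$ and $x^i+h+C_3\Pi$ are disjoint and lie in $[0,1]^2$. Let $U_i(t,x)=U(t,x-x^i)$. For each $i$, select either $U_i$ or $U_i(\cdot-h)$. The selected functions have disjoint supports, so their sum belongs to $\cS$. These sums have the form
\[
u_\omega=\bar u+\sum_{i=1}^n\omega_ig_i,\qquad g_i=\tfrac12\bigl(U_i(\cdot-h)-U_i\bigr),\qquad\omega\in\{-1,1\}^n .
\]
At each time $t\le1$, the $g_i$ are orthogonal and have equal norms, with $\|g_i\|_2^2\approx\delta^5$.

We choose $\omega$ uniformly at random. By Fubini's theorem it suffices to bound expectations from below at a fixed time, uniformly in $t\in(0,1)$. We omit $t$ from the notation.

\subsubsection{Proof of (i) and (ii)}

Let $S_\lambda^2=\sum_i|\langle g_i,\phi_\lambda\rangle|^2$. By symmetry and Khintchine's inequality, $\EE|\langle u_\omega,\phi_\lambda\rangle|\gtrsim S_\lambda$. The lower frame bound gives $\sum_\lambda S_\lambda^2\gtrsim n\delta^5\approx\delta^2$. Thus, by Jensen's inequality, for $1\le p<2$,
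\begin{equation}\label{eq:khin}
\bigl(\EE\|(\langle u_\omega,\phi_\lambda\rangle)_\lambda\|_{\ell^p}\bigr)^p\gtrsim\sum_\lambda S_\lambda^p\gtrsim\delta^2\bigl(\sup_\lambda S_\lambda\bigr)^{p-2}.
\end{equation}
Frame elements are bounded in $L^2$, so Bessel's inequality for the $g_i$ gives $S_\lambda^2\lesssim\delta^5$. The right side of \eqref{eq:khin} is then at least a multiple of $\delta^{5p/2-3}$. For $p<6/5$ this is unbounded as $\delta\to0$, which proves (i).

For an isotropic frame, write $\langle g_i,\phi_\lambda\rangle=\frac12\langle U_i,\Delta_h\phi_\lambda\rangle$. The function $\Delta_h\phi_\lambda$ is supported in two discs of radius $r_\lambda$, and $U_i$ in a strip of width $O(\delta^2)$. So their supports meet in a set of measure $O(r_\lambda\delta^2)$. The $U_i$ have disjoint supports and are bounded by $\delta$. By the Cauchy--Schwarz inequality,
\[
S_\lambda^2\lesssim\delta^4r_\lambda\|\Delta_h\phi_\lambda\|_2^2\lesssim\delta^6 .
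\]
Now \eqref{eq:khin} gives the lower bound $\delta^{3p-4}$, which proves (ii).

\subsubsection{Proof of (iii)}

Let $Y$ be the span of $\bar u$ and $N$ of the $\phi_i$ with $i\le N^\alpha$. There are at most $N^{\alpha N}$ such spaces. The map which sends $\omega\in\RR^n$ to the orthogonal projection of $\sum_i\omega_ig_i/\|g_i\|_2$ onto $Y$ is a contraction of real rank at most $2N+2$. So the norm of this projection is at most $|P\omega|$, for some orthogonal projection $P$ of $\RR^n$ of that rank.

Let $\xi$ be an independent standard Gaussian vector in $\RR^n$. Since $\cosh x\le e^{x^2/2}$,
\[
\EE\,e^{|P\omega|^2/4}=\EE\,e^{\langle P\xi,\omega\rangle/\sqrt2}\le\EE\,e^{|P\xi|^2/4}\le2^{N+1}.
\]
The probability that $|P\omega|^2\ge n/2$ for some $Y$ is thus at most $N^{\alpha N}2^{N+1}e^{-n/8}$. Choose $\delta=c\,(N\log N)^{-1/3}$, with $c$ so small that this probability is at most $\frac12$. For the remaining $\omega$,
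\[
\operatorname{err}_N(u_\omega)^2\ge\tfrac n2\|g_1\|_2^2\gtrsim\delta^2 .
\]
Hence $\EE\operatorname{err}_N(u_\omega)\gtrsim\delta$, and the theorem is proved. \qed

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BC81} P. B\'enilan and M. G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in: Contributions to Analysis and Geometry, Johns Hopkins University Press, 1981.

\bibitem{Bre09} Y. Brenier, \emph{$L^2$ formulation of multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal. \textbf{193} (2009).

\bibitem{CD04} E. J. Cand\`es and D. L. Donoho, \emph{New tight frames of curvelets and optimal representations of objects with piecewise $C^2$ singularities}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{CHJ26} C. Cheverry, R. Harb, and S. Junca, \emph{Supercritical geometric optics for multidimensional scalar conservation laws}, arXiv:2610.35034.

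\bibitem{DKLSW} W. Dahmen, G. Kutyniok, W.-Q Lim, C. Schwab, and G. Welper, \emph{Adaptive anisotropic Petrov--Galerkin methods for first order transport equations}, arXiv:1601.00193.

\bibitem{DG05} C. De Lellis and F. Golse, \emph{A quantitative compactness estimate for scalar conservation laws}, Comm. Pure Appl. Math. \textbf{58} (2005).

\bibitem{DOW03} C. De Lellis, F. Otto, and M. Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. \textbf{170} (2003).

\bibitem{DL90} R. A. DeVore and B. J. Lucier, \emph{High order regularity for conservation laws}, Indiana Univ. Math. J. \textbf{39} (1990).

\bibitem{Don01} D. L. Donoho, \emph{Sparse components of images and optimal atomic decompositions}, Constr. Approx. \textbf{17} (2001).

\bibitem{GGJJ} S. S. Ghoshal, B. Guelmame, A. Jana, and S. Junca, \emph{Optimal regularity for all time for entropy solutions of conservation laws in $BV^s$}, arXiv:2402.15250.

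\bibitem{GO16} P. Grohs and A. Obermeier, \emph{Optimal adaptive ridgelet schemes for linear transport equations}, arXiv:1409.1881.

\bibitem{GL07} K. Guo and D. Labate, \emph{Optimally sparse multidimensional representation using shearlets}, SIAM J. Math. Anal. \textbf{39} (2007).

\bibitem{Jab09} P.-E. Jabin, \emph{Some regularizing methods for transport equations and the regularity of solutions to scalar conservation laws}, S\'eminaire Goulaouic--Schwartz (2008--2009), Exp. no.~16.

\bibitem{Jun14} S. Junca, \emph{High frequency waves and the maximal smoothing effect for nonlinear scalar conservation laws}, SIAM J. Math. Anal. \textbf{46} (2014).

\bibitem{KKL12} P. Kittipoom, G. Kutyniok, and W.-Q Lim, \emph{Construction of compactly supported shearlet frames}, Constr. Approx. \textbf{35} (2012); arXiv:1003.5481.

\bibitem{Kru70} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR-Sb. \textbf{10} (1970).

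\bibitem{KL11} G. Kutyniok and W.-Q Lim, \emph{Compactly supported shearlets are optimally sparse}, J. Approx. Theory \textbf{163} (2011).

\bibitem{LPT94} P.-L. Lions, B. Perthame, and E. Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. \textbf{7} (1994).

\bibitem{Sil19} L. Silvestre, \emph{Oscillation properties of scalar conservation laws}, Comm. Pure Appl. Math. \textbf{72} (2019); numbering as in arXiv:1708.03401.

\bibitem{TT07} E. Tadmor and T. Tao, \emph{Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs}, Comm. Pure Appl. Math. \textbf{60} (2007).

\end{thebibliography}

\end{document}
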